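\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,framed}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Fresh}{\mathsf{Fresh}}
\newcommand{\Copy}{\mathsf{Copy}}
\newcommand{\Lin}{\mathsf{Lin}}
\newcommand{\Read}{\mathsf{Read}}
\newcommand{\Open}{\mathsf{Open}}
\newcommand{\Load}{\mathsf{Load}}
\newcommand{\Extract}{\mathsf{ExtractTriples}}

\title{Private Circuits against Constant-Rate Mobile Eavesdroppers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Ishai, Sahai and Wagner (CRYPTO 2003) showed how to protect a circuit from an eavesdropper who probes its wires. Their compiler tolerates $t$ probes in every region of $\Theta(t^2)$ gates, so the fraction of the circuit that may leak vanishes as $t$ grows. Andrychowicz, Dziembowski and Faust (EUROCRYPT 2016) raised this \emph{leakage rate} to $\Omega(1/\log t)$, and to a constant for affine circuits. For general circuits, a constant rate has been known when the probes fall at \emph{random}.

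We obtain a constant rate for all circuits against \emph{worst-case}, adaptive probes. Privacy is perfect and lasts for any number of invocations. We prove:
\begin{itemize}
\item \textbf{Constant Leakage Rate with Linear Overhead.} Every stateful Boolean circuit of size $s$ compiles into a Boolean circuit of size $O(st+t^2)$, divided into regions of $\Theta(t)$ gates, that tolerates $t$ probes in every region.
\item \textbf{Mobile Privacy on Constant-Degree Networks.} Every computation on $k$ bits can be run on a constant-degree network of $O(k)$ nodes with $O(1)$ bits of memory each, while an eavesdropper reads an arbitrary constant fraction of the nodes in every round.
\end{itemize}
The construction adapts the key-extraction method of Fischer and Parter (PODC 2023) from random keys to random products. It uses expander codes and algebraic-geometry codes.
\end{abstract}

\section{Introduction}

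A device that computes on a secret key leaks information about its intermediate values, for example through its power consumption. The \emph{probing model} of Ishai, Sahai and Wagner \cite{ISW03} describes such attacks by an eavesdropper who reads some wires of a circuit and may move her probes between invocations. It is the standard basis for the analysis of masking countermeasures.

A larger computation can be expected to leak more, so the natural measure of protection is the fraction of the circuit that may be read. In the \emph{region probing model} \cite{ISW03,ADF16}, the protected circuit is divided into regions, and the eavesdropper probes all of them. The number of probes allowed in a region is at least a security parameter $t$. The ratio between this number and the size of the region is the \emph{leakage rate}. By the reduction of Duc, Dziembowski and Faust \cite{DDF14}, this rate governs the level of physical noise that suffices for security. If the rate vanishes with $t$, then stronger security calls for ever noisier hardware. This leads to the following question.

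\begin{question}\label{q:main}
Can every circuit be protected from worst-case probes at a leakage rate that is an absolute constant? If so, at what cost in size?
\end{question}

\noindent\textbf{Line 1: Worst-Case Probes.}
The compiler of \cite{ISW03} has size overhead $O(t^2)$ and rate $\Theta(1/t)$. The work closest to ours is that of Andrychowicz, Dziembowski and Faust \cite{ADF16}. They achieve perfect security at rate $\Omega(1/\log t)$ for general circuits, and at a constant rate for circuits with only affine gates. The missing case of Question~\ref{q:main} is therefore multiplication. Later work reached rate $\Omega(1/\log t)$ with quasilinear overhead over large fields \cite{GJR18,GPRV21}. Methods from multiparty computation also reduce the overhead \cite{ADDFP15}. To our knowledge, the logarithmic loss in the rate has not been removed.

\smallskip
\noindent\textbf{Line 2: Random Probes.}
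If every wire leaks independently, a constant leakage probability can be tolerated with statistical security. This was proved by Ajtai \cite{Ajt11}, who also obtained statistical security against adaptively timed leakage in a RAM model. Further circuit constructions appear in \cite{ADF16,AIS18,BCPRT20}. Their overhead is polynomial in the security parameter, and \cite{BRTV21} studies how to approach quasilinear overhead. Security against random probes allows some small sets of wires to reveal the secret, and a worst-case eavesdropper would choose exactly these sets.

\smallskip
\noindent\textbf{Line 3: Mobile Adversaries in Networks.}
Ostrovsky and Yung \cite{OY91} introduced adversaries that corrupt a changing set of parties. A constant fraction of corruptions can be tolerated by protocols in which all parties talk to one another and store many shares \cite{OY91,BELO14,DDG23}. For general graphs, Fischer and Parter \cite{FP23} reduce a mobile eavesdropper on the edges to a static one. The nodes exchange a pool of random values, extract keys from it with a Vandermonde matrix \cite{CGH85}, and use the keys as one-time pads. Although the eavesdropper moves through the whole network, only a small set of edges ends up with compromised keys. The memory and the local computation of the nodes are assumed not to leak.

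\smallskip
\noindent\textbf{New: Extraction when the Extractor Leaks.}
We bring the plan of \cite{FP23} into the circuit, where nothing is free of leakage. Two changes are needed. The pool must contain random products, since pads alone do not support multiplication. Also, the pool must be stored and the extractor evaluated while the eavesdropper keeps probing.

\smallskip
\noindent\textbf{Related Setting: Adversarial Fault Tolerance.}
In the corresponding question for correctness, the adversary alters a fraction of the bits at every step. Recent classical \cite{ABGNV26} and quantum \cite{BGV26} schemes tolerate an $N^{-o(1)}$ fraction of their $N$ bits or qudits. Quantum fault tolerance is known to be connected to classical leakage resilience \cite{LRR19}. Our eavesdropper is passive, and we use none of these results.

\subsection{New Results}

\noindent\textbf{Private Circuits at a Constant Rate.}
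Our main theorem answers Question~\ref{q:main}. The formal definitions are in Section~\ref{sec:model}.

\begin{theorem}[Constant-Rate Compiler]\label{thm:main}
There are an absolute constant $B$ and a polynomial-time compiler with the following guarantee. For every $t\ge1$, it turns a stateful Boolean circuit of size $s$ into a Boolean circuit of size $O(st+t^2)$, whose gates are partitioned into regions of between $t$ and $Bt$ gates. The compiled circuit is perfectly private against an adaptive eavesdropper who probes $t$ gates of every region in every cycle.
\end{theorem}

The rate is thus at least $1/B$, and the overhead is $O(t)$ whenever $s\ge t$. Only the one-time encoding of the initial state is assumed not to leak.

\smallskip
\noindent\textbf{Stronger Eavesdroppers: One Global Budget.}
Regions force the eavesdropper to spread her probes, and a stored value is exposed only at the gates that touch it. Our second theorem removes both restrictions. The eavesdropper may concentrate all her probes anywhere in the device, and she may read idle memory again at every time step.

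\begin{theorem}[Constant-Degree Networks]\label{thm:network}
There is an absolute constant $\varepsilon>0$ such that for every $k$ there is a constant-degree network on $N=\Theta(k)$ nodes with the following property. It can run any stateful circuit of size $s$ and space $k$ in $O((s+k)\log N)$ rounds per cycle, with $O(1)$-bit messages and $O(1)$ bits of memory per node. The execution is perfectly private against an adaptive eavesdropper who reads any $\varepsilon N$ nodes in every round.
\end{theorem}

The leakage rate, the degree and the total memory are all optimal up to constant factors. We make no such claim for the running time, since the gates are evaluated one at a time.

\smallskip
\noindent\textbf{An Application.}
For random probes, Theorem~\ref{thm:main} gives an overhead that is linear in the security parameter.

\begin{corollary}[Random Probing]\label{cor:random}
There is an absolute constant $p_0>0$ such that for every $\kappa\ge1$, every stateful circuit of size $s$ compiles into one of size $O(st+t^2)$, where $t=O(\kappa+\log s)$, with the following property. If each gate leaks independently with probability $p_0$, the leakage can be simulated with statistical error $2^{-\kappa}$ per cycle.
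\end{corollary}

We have not tried to optimize any of the constants.

\subsection{Technical Overview}

\noindent\textbf{The Difficulty with Multiplication.}
Write a secret as a sum of $N=\Theta(t)$ shares. The shares can be refreshed with $O(N)$ gates by passing random values along the edges of an expander, and this handles affine gates at a constant rate \cite{Ajt11,ADF16}. To multiply, one would like to switch to a multiplicative scheme such as Shamir's. The switch is a dense linear map, so its intermediate values must themselves be shared. They must then be unshared before they reach an actual multiplication gate. Halving the number of shares at each step takes $\log t$ steps, and every step may expose a new constant fraction of the values. This approach therefore loses a logarithm in the rate.

\smallskip
\noindent\textbf{Multiply First, Extract Later.}
We reverse the order. The circuit draws two random vectors $r,r'$ and multiplies them coordinatewise in the clear. It then hides $r$, $r'$ and their product in a single constant-depth step. These three vectors are the pool. We show that $O(t)$ of its coordinates are exposed on the way in, and that all later probes expose nothing more. From the pool we extract $\Omega(t)$ perfectly secret triples $(a,b,ab)$. The extraction follows the combiners of \cite{HIKN08,CP17}, and uses only linear operations and openings. Each triple then supplies the one-time pads for one multiplication gate, by Beaver's method \cite{Bea91}.

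\smallskip
\noindent\textbf{Key Observation: Differences Can Evade the Probes.}
We store a vector $x$ as a word $w$ with $Gw=x$, where the rows of $G$ belong to an expander code. This is coset coding, as used for wiretap channels \cite{OW84,TDC07}. If $G$ is systematic, then $(x,0)$ is already such a word, so loading is local. If $H$ is the sparse parity-check matrix of the code, then adding $H^{T}\rho$ for a random $\rho$ is a local refresh.

Consider two executions that store different vectors. Their words differ by some $\delta$, and the eavesdropper cannot tell them apart as long as $\delta$ vanishes wherever she looks. By shifting the refresh coins that she does not see, we can change $\delta$ so that it vanishes wherever she will look \emph{next}. Expansion guarantees that this is possible at every step. The only difference that we cannot choose is the one at the moment of loading. Thus the mobile eavesdropper is no stronger than a static one who sees a small part of the pool.

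\smallskip
\noindent\textbf{Obtaining Linear Overhead.}
Any fixed linear form in a stored vector, however dense, can be turned into an additive sharing with $O(t)$ gates. We arrange the extraction so that it uses $O(t)$ such forms for $\Omega(t)$ triples.

\subsection{Preliminaries}

Throughout, $\F$ is the field with $256$ elements. A field operation is a Boolean circuit of constant size, and a uniform field element is given by eight random bits. We write $[N]=\{1,\dots,N\}$. For vectors $u,v$, we write $u\circ v$ for the coordinatewise product, $\langle u,v\rangle=\sum_p u_pv_p$, and $|v|$ for the size of $\supp(v)$. The restriction of $v$ to a set $S$ is $v|_S$. A row of a matrix \emph{meets} a column if their common entry is nonzero.

\subsection{Model and Security Notions}\label{sec:model}

\noindent\textbf{Stateful Circuits.}
Gates have fan-in and fan-out at most two. A \emph{stateful circuit} $C$ is a deterministic Boolean circuit that, in each \emph{cycle}, maps a secret state and a public input to a new state and a public output. Its \emph{size} counts its gates and its state, input and output bits. It has \emph{space} $k$ if its gates can be ordered so that at most $k$ bits, including state, inputs and outputs, have to be held at any time.

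A compiler produces a circuit $\widehat C$, which may contain random-bit gates, and a randomized encoder for the initial state. The encoder runs once and is not observed. The outputs of $\widehat C$ must always equal those of $C$.

\smallskip
\noindent\textbf{Perfect Privacy.}
The eavesdropper is computationally unbounded. In every cycle she chooses the input, receives the output, and probes up to $t$ gates in each region. A probe reveals the values on all wires touching the gate. Each of her choices may depend on everything that she has seen.

We call $\widehat C$ \emph{perfectly private} if there is a polynomial-time simulator that answers her probes given only the input and output of each cycle. For every initial state and every number of cycles, her real and simulated views must have the same distribution.

\smallskip
\noindent\textbf{Networks.}
Networks are synchronous. Besides its memory, a node has private coins, the round number, and a public read-only program that depends only on $C$. As usual with mobile adversaries, nodes can erase data. Reading a node in a round reveals its memory, its coins and its messages in that round. The $j$th input bit is given to node $j$, and the $j$th output bit is produced there. The initial memories are set by the encoder, and perfect privacy is defined as above.

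\subsection{Useful Tools}

\noindent\textbf{Tool 1: Expanders.}
We use edge expanders \cite{HLW06} and the unique-neighbor expanders that underlie expander codes \cite{SS96,CRVW02}.

\begin{lemma}[\cite{HLW06,SS96,CRVW02}]\label{lem:exp}
There are constants $\alpha\in(0,1/2]$ and $\Delta\ge2$ such that for every sufficiently large $N$, the following can be constructed in polynomial time.
\begin{enumerate}
\item A multigraph on $[N]$ of maximum degree at most $\Delta$, in which every set $S$ of at most $N/2$ vertices has at least $|S|$ outgoing edges.
\item A $0/1$ matrix with $N$ columns, at most $N/2$ rows, and at most $\Delta$ ones in each row and column, such that for every set $S$ of at most $\alpha N$ columns, at least $|S|$ rows meet exactly one column of $S$.
\end{enumerate}
\end{lemma}

Let $H_0$ be the signed edge-vertex incidence matrix of the first object, and let $H_1$ be the second object. We view both over $\F$ and delete zero rows. A row that meets exactly one column of $\supp(c)$ gives a nonzero entry of $Hc$. Hence for $H\in\{H_0,H_1\}$,
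\begin{equation}\label{eq:expand}
|c|\le\alpha N\quad\Longrightarrow\quad |c|\le|Hc|.
\end{equation}

\noindent\textbf{Tool 2: Multiplicative Codes.}
The next lemma takes the place of the Vandermonde extractor. It is the algebraic-geometry secret sharing of Chen and Cramer \cite{CC06}, with many secrets.

\begin{lemma}\label{lem:ag}
There is a constant $\gamma>0$ such that for every sufficiently large $n$, one can construct in polynomial time an integer $m\ge\gamma n$, a subspace $A\subseteq\F^n$ and a linear map $\Lambda:\F^n\to\F^m$ satisfying:
\begin{enumerate}
\item $\Lambda(a\circ b)=\Lambda a\circ\Lambda b$ for all $a,b\in A$.
\item For every $S\subseteq[n]$ with $|S|\le m$, the map $\Lambda$ sends $\{a\in A: a|_S=0\}$ onto $\F^m$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Garcia--Stichtenoth tower \cite{GS96} gives curves over $\F$ whose genera $g_i$ tend to infinity, with $g_{i+1}/g_i$ bounded and with at least $(15-o(1))g_i$ rational points. The associated one-point codes can be constructed in polynomial time \cite{SAK01}. Take the largest genus $g$ with $8g+1\le n$, and set $m=g=\Omega(n)$. Besides the point at infinity $O$, fix $8g+1$ \emph{share} points and $g$ further \emph{secret} points.

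Let $\mathcal L(d)$ be the space of functions with a pole of order at most $d$ at $O$ and no other poles. A function in $\mathcal L(8g)$ is determined by its values at the share points. Identify it with this vector of values, padded with zeros to length $n$. Let $\Lambda$ return its values at the secret points, and extend $\Lambda$ linearly to $\F^n$. Put $A=\mathcal L(4g)$.

The product of two functions in $A$ lies in $\mathcal L(8g)$, which gives the first property. Since $4g-2g\ge2g-1$, the Riemann--Roch theorem shows that a function in $A$ can take arbitrary values at any $2g$ of the chosen points. This gives the second property.
\end{proof}

\noindent\textbf{Parameters.}
We set $N=Kt$ and $n=N/2$. Here $K$ is an even constant, large enough that both lemmas apply and
\begin{equation}\label{eq:params}
5\Delta t\le\alpha N,\qquad 2\Delta t\le m.
\end{equation}

\noindent\textbf{Roadmap.}
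Section~\ref{sec:static} introduces a small instruction set and reduces mobile probing of its programs to static leakage. Section~\ref{sec:compiler} builds the compiler from these instructions and proves Theorem~\ref{thm:main}. Section~\ref{sec:apps} proves Theorem~\ref{thm:network} and Corollary~\ref{cor:random}.

\section{From Mobile Probes to Static Leakage}\label{sec:static}

\subsection{Registers and Instructions}

Let $G_0=(1,\dots,1)\in\F^{1\times N}$. The kernel of $H_1$ has dimension at least $n$. After permuting the columns of $H_1$, we can therefore choose $G_1\in\F^{n\times N}$ whose rows lie in this kernel and whose first $n$ columns form the identity matrix. Both $G_0$ and $G_1$ have full row rank, and $G_iH_i^T=0$ for $i\in\{0,1\}$.

A \emph{register} is a word $w\in\F^N$ with a type $i\in\{0,1\}$. Its \emph{content} is $G_iw$. Registers of type $0$ are called \emph{scalar registers}, and those of type $1$ are called \emph{vector registers}. To \emph{refresh} a word $v$ of type $i$ is to output $v+H_i^T\rho$ for a new uniform vector of coins $\rho$. This preserves the content. We use six instructions.

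\begin{framed}
\begin{itemize}
\item $\Fresh$ outputs a uniformly random register of a specified type.
\item $\Copy(w)$ refreshes the register $w$, of either type.
\item $\Lin(w,w';\beta,\beta',\mu)$ refreshes the scalar word $\beta w+\beta'w'+(\mu,0,\dots,0)$. The operands $w,w'$ are scalar registers, and either or both may be omitted.
\item $\Read(w,u)$ takes a vector register $w$ and a vector $u\in\F^n$ fixed at compile time. It refreshes the scalar word $(G_1^Tu)\circ w$, whose content is $\langle u,G_1w\rangle$.
\item $\Open(w)$ refreshes the scalar register $w$ and \emph{publishes} the resulting word. The sum of its entries, called the \emph{opened value}, is computed in the clear.
\item $\Load$ draws uniform $r,r'\in\F^n$. It independently refreshes the three vector words $(r,0)$, $(r',0)$ and $(r\circ r',0)$, whose contents are $r$, $r'$ and $r\circ r'$.
\end{itemize}
\end{framed}

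The coefficients $\beta,\beta',\mu$ of a $\Lin$ instruction are computed by a circuit of size $O(N)$ from the public inputs and earlier opened values. A \emph{program} is a fixed sequence of instructions in which every register is an operand of at most two instructions. Any sequence can be put in this form by inserting $\Copy$ instructions, which increases its length by a constant factor.

\smallskip
\noindent\textbf{Cells.}
For $p\in[N]$, \emph{cell} $p$ of an instruction consists of the $p$th entries of its operands and outputs, together with its coins $\rho_j$ for all rows $j$ that meet column $p$. For $\Load$ and $p\le n$, it also includes $r_p$ and $r'_p$. The \emph{public data} are the public inputs and all published words.

Since $H_0$ and $H_1$ are sparse, an instruction is a Boolean circuit with $O(N)$ gates. We assign $O(1)$ gates to each cell, and these touch only functions of that cell and of the public data. The gates that draw and distribute $\rho_j$ are assigned to one of the cells that contain it. All remaining gates touch only functions of the public data. They add up published words, compute and distribute coefficients, and copy the public values that the instruction uses. Therefore $t$ probes into an instruction reveal no more than $t$ of its cells and the public data.

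A \emph{probe pattern} specifies a set $P_I\subseteq[N]$ of at most $t$ cells for each instruction $I$. The \emph{view} consists of all these cells and all public data.

\subsection{Analysis}

Fix $H\in\{H_0,H_1\}$ and $P\subseteq[N]$ with $|P|\le t$. Let $Q$ be the set of rows that meet a column of $P$, so that $|Q|\le\Delta t$. These are the rows whose coins are seen. Define
\[
U=\{c\in\F^N:\ |c|\le\alpha N,\ \supp(Hc)\subseteq Q\},
\qquad
\overline P=\bigcup_{c\in U}\supp(c).
\]
We call $\overline P$ the \emph{closure} of $P$ with respect to $H$.

\begin{lemma}\label{lem:closure}
$P\subseteq\overline P$ and $|\overline P|\le2\Delta t$.
\end{lemma}

\begin{proof}
The unit vector at any $p\in P$ lies in $U$, so $P\subseteq\overline P$. By \eqref{eq:expand}, every $c\in U$ has $|c|\le|Q|\le\Delta t$. A linear combination of two members of $U$ thus has weight at most $2\Delta t\le\alpha N$, and so $U$ is a subspace. A uniform member of $U$ is nonzero at each position of $\overline P$ with probability at least $1/2$. Taking the expected weight gives $|\overline P|/2\le\Delta t$.
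\end{proof}

\begin{lemma}[Evasion]\label{lem:evade}
Suppose that $\delta\in\F^N$ vanishes on $\overline P$.
\begin{enumerate}
\item For every $S\subseteq[N]$ with $|S|\le\alpha N$, there is a vector $\eta$ with $\eta|_Q=0$ such that $\delta+H^T\eta$ vanishes on $S$.
\item If $H=H_0$ and $\sum_p\delta_p=0$, then the same holds for $S=[N]$.
\end{enumerate}
\end{lemma}

\begin{proof}
We need to solve the linear system $(H^T\eta)|_S=-\delta|_S$ in the unknowns $\eta_j$, $j\notin Q$. By duality, a solution exists if $\langle c,\delta\rangle=0$ for every $c$ with $\supp(c)\subseteq S$ and $\supp(Hc)\subseteq Q$.

In the first case, such a vector $c$ belongs to $U$. It is supported on $\overline P$, and hence $\langle c,\delta\rangle=0$.

In the second case, partition $[N]$ into classes according to the value of $c$. Every edge between two classes is in $Q$. Each class of size at most $N/2$ has at least as many outgoing edges as vertices. Together these classes therefore contain at most $2|Q|\le\alpha N<N$ vertices, and the other vertices form a single class. Thus $c$ is the sum of a constant vector and a vector $c'$ of weight at most $\alpha N$. Since $H_0c'=H_0c$, we have $c'\in U$. Both summands are orthogonal to $\delta$.
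\end{proof}

Now fix a program, its public inputs and a probe pattern. For each instruction $I$ other than $\Fresh$, let $\overline{P_I}$ be the closure of $P_I$ with respect to the matrix that $I$ uses for refreshing.

\begin{definition}
The \emph{hidden values} of an execution are the contents of its $\Fresh$ registers and the pairs $(r,r')$ of its $\Load$ instructions. The \emph{exposed set} of a $\Load$ instruction $I$ is $\overline{P_I}\cap[n]$. The \emph{static view} consists of all opened values, together with the restriction of each pair $(r,r')$ to its exposed set.
\end{definition}

The hidden values determine the contents of all registers, and hence the static view. By Lemma~\ref{lem:closure} and \eqref{eq:params}, every exposed set has size at most $m$.

\begin{theorem}[Mobile-to-Static Reduction]\label{thm:static}
Let $X$ and $X'$ be two assignments to the hidden values that have the same static view. Then the view conditioned on $X$ and the view conditioned on $X'$ are identically distributed.
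\end{theorem}

\begin{proof}
Given the hidden values, the remaining randomness consists of the refresh coins and the $\Fresh$ words. These are independent. The coins are uniform, and each $\Fresh$ word is uniform among the words with its prescribed content. We construct a translation that maps the randomness for $X$ to the randomness for $X'$ and preserves the view. A translation is a bijection, so this proves the theorem.

The opened values are the same under $X$ and $X'$. Hence all coefficients of $\Lin$ instructions are constants, and they are the same in both executions. For a register $w$ created by an instruction $I$, define
\[
S(w)=P_I\ \cup\bigcup_{J\text{ has operand }w}\overline{P_J}.
\]
By Lemma~\ref{lem:closure} and \eqref{eq:params}, $|S(w)|\le t+4\Delta t\le\alpha N$. We process the instructions in order and maintain the following invariant. \emph{The two versions of each register $w$ differ by a vector $\delta_w$ that does not depend on the randomness and that vanishes on $S(w)$.}

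\smallskip
\noindent\textbf{Case 1: $I$ is $\Fresh$, of type $i$.}
The row space of $G_i$ lies in $\ker H_i$. By \eqref{eq:expand}, it contains no nonzero vector supported on $S(w)$. So $G_i$ still has full row rank after the columns in $S(w)$ are removed. We can thus choose $\delta_w$ that vanishes on $S(w)$ and for which $G_i\delta_w$ is the difference between the two prescribed contents. We translate $w$ by $\delta_w$.

\smallskip
\noindent\textbf{Case 2: $I$ is $\Copy$, $\Lin$ or $\Read$.}
Let $\delta$ be the difference between the two words before refreshing. Its $p$th entry is a fixed linear combination of the $p$th entries of the differences of the operands. By the invariant, $\delta$ vanishes on $\overline{P_I}$. Let $w$ be the output, and apply Lemma~\ref{lem:evade}(1) with $S=S(w)$. We translate the coins by the resulting $\eta$, so that $\delta_w=\delta+H^T\eta$ vanishes on $S(w)$.

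\smallskip
\noindent\textbf{Case 3: $I$ is $\Load$.}
The two pairs $(r,r')$ agree on the exposed set, and so do their products. Each of the three words therefore has, before refreshing, a fixed difference that vanishes on $\overline{P_I}$. We treat each of them as in Case 2.

\smallskip
\noindent\textbf{Case 4: $I$ is $\Open(w)$.}
The vector $\delta_w$ vanishes on $\overline{P_I}$. Its entries sum to zero, because the two opened values are equal. By Lemma~\ref{lem:evade}(2), we can translate the coins so that the two published words are identical.

\smallskip
The public data are preserved by Case 4. Consider a probed cell $p\in P_I$. Its operand and output entries are preserved by the invariant, since $P_I\subseteq\overline{P_I}$. Its coins are preserved because each $\eta$ vanishes on the rows that meet $P_I$. If $I$ is $\Load$ and $p\le n$, then $p$ is exposed, so $r_p$ and $r'_p$ are preserved too. The two views are therefore equal.
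\end{proof}

\section{Private Circuits at a Constant Leakage Rate}\label{sec:compiler}

We now write a program whose static view reveals nothing beyond the outputs. We write $\llbracket x\rrbracket$ for a scalar register with content $x$.

\subsection{Sub-Procedures for Pads and Triples}

\noindent\textbf{Sealing and Fetching.}
A \emph{pad} is a $\Fresh$ vector register. The coordinates of its content $y\in\F^n$ are its \emph{slots}. To \emph{seal} $\llbracket x_j\rrbracket$ in slot $j$, we read $\llbracket y_j\rrbracket$ and open the ciphertext $d_j=x_j-y_j$. No slot is used for more than one seal.

For a fixed vector $u$ supported on the used slots, we \emph{fetch} $\llbracket\sum_ju_jx_j\rrbracket$ by reading $\llbracket\langle u,y\rangle\rrbracket$ and adding the public constant $\sum_ju_jd_j$. Sealing and fetching take $O(1)$ instructions each.

\smallskip
\noindent\textbf{Extracting Triples.}
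Let $A$ and $\Lambda$ be as in Lemma~\ref{lem:ag}, and fix a linear projection $\Pi$ of $\F^n$ onto $A$. We call one run of the following procedure a \emph{batch}.

\begin{framed}
\noindent\textbf{Procedure $\Extract$:}
\begin{enumerate}
\item Run $\Load$ to obtain vector registers with contents $r$, $r'$ and $z=r\circ r'$. Create a pad.
\item Read and open each coordinate of $e=r-\Pi r$ and of $e'=r'-\Pi r'$.
\item For each $p\in[n]$, read $\llbracket r_p\rrbracket$, $\llbracket r'_p\rrbracket$ and $\llbracket z_p\rrbracket$. Use $\Lin$ to compute $\llbracket h_p\rrbracket$, where
\[
h_p=z_p-e'_pr_p-e_pr'_p+e_pe'_p,
\]
and seal it in slot $p$.
\item When triple number $i\in[m]$ is requested, read $\llbracket a_i\rrbracket$ and $\llbracket b_i\rrbracket$ and fetch $\llbracket c_i\rrbracket$, where
\[
a_i=(\Lambda\Pi r)_i,\qquad b_i=(\Lambda\Pi r')_i,\qquad c_i=(\Lambda h)_i.
\]
\end{enumerate}
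\end{framed}

Steps 1--3 take $O(n)$ instructions, and each request takes $O(1)$. Every linear form that is read is fixed at compile time.

\begin{lemma}\label{lem:triples}
We have $c_i=a_ib_i$ for all $i\in[m]$. Moreover, for every fixed $S\subseteq[n]$ with $|S|\le m$, the $2m$ values $a_i,b_i$ are uniform and independent conditioned on $(e,e',r|_S,r'|_S)$.
\end{lemma}

\begin{proof}
We have $h=(r-e)\circ(r'-e')=\Pi r\circ\Pi r'$, so the first claim follows from Lemma~\ref{lem:ag}(1). Conditioned on $e$ and $r|_S$, the vector $r$ is uniform in a coset of $\{a\in A:a|_S=0\}$. On this subspace $\Lambda\Pi$ equals $\Lambda$, which is onto $\F^m$ by Lemma~\ref{lem:ag}(2). Hence $\Lambda\Pi r$ is uniform. The same holds, independently, for $r'$.
\end{proof}

\subsection{The Compiler}

\noindent\textbf{Step (1): Arithmetization.}
View bits as elements of $\F$. Every Boolean gate is then computed by one multiplication and $O(1)$ affine operations. We also add a trapdoor for the simulator, in the style of \cite{FLS90}. The state receives an extra element $f$ that never changes, and that the encoder sets to $0$. In each cycle, every output $o$ receives a new auxiliary value $\tau$ and is replaced by
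\[
o+f\cdot(\tau-o).
\]
Call the resulting arithmetic circuit $C'$. It has size $O(s)$, and for $f=0$ it behaves as $C$.

\smallskip
\noindent\textbf{Step (2): Gate-by-Gate Simulation.}
Each wire of $C'$ is held in a scalar register. The encoder stores each element of the initial state as a uniform word with that content. Each $\tau$ is the content of a $\Fresh$ scalar register. Public inputs and affine gates are handled by $\Lin$, and outputs by $\Open$.

To multiply $\llbracket x\rrbracket$ and $\llbracket x'\rrbracket$, we request an unused triple $(a,b,c)$ and open $d=x-a$ and $d'=x'-b$. We then use $\Lin$ to compute
\[
\llbracket xx'\rrbracket=\llbracket c+db+d'a+dd'\rrbracket.
\]
A new batch is started whenever no triple is available. Unused triples are discarded at the end of the cycle. We apply $\Copy$ to each state register at the start and at the end of a cycle, so that any number of consecutive cycles forms a program.

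\smallskip
\noindent\textbf{Step (3): Regions.}
The circuit $\widehat C$ implements the instructions of one cycle. Each instruction is one region, padded if necessary to at least $t$ gates.

\subsection{Analysis}

Unroll any number of cycles into a single program. We regard the initial state registers as unprobed $\Fresh$ registers with prescribed contents. The \emph{secrets} are the initial state, including $f$, and the values $\tau$ of all cycles. We first consider a fixed probe pattern. The next lemma also allows the additional operations that Section~\ref{sec:apps} needs.

\begin{lemma}\label{lem:fixed}
Fix the public inputs and a probe pattern. If two assignments to the secrets give the same outputs, then they give identically distributed views. This remains true if the program performs additional copies, and seals wire values of $C'$ in additional pads and later fetches them.
\end{lemma}

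\begin{proof}
By Theorem~\ref{thm:static}, the distribution of the view is determined by the distribution of the static view. It suffices to show that the latter depends on the secrets only through the outputs.

Fix the secrets. This fixes the value of every wire of $C'$. The other hidden values are the pairs $(r,r')$ and the contents of the pads, and they are uniform and independent. The static view has four parts:
\begin{enumerate}
\item the tuple $(e,e',r|_S,r'|_S)$ of every batch, where $S$ is its exposed set;
\item the values $d,d'$ opened at the multiplication gates;
\item the ciphertexts of all seals;
\item the outputs.
\end{enumerate}
Part 1 does not involve the secrets. Conditioned on part 1, all values $a_i,b_i$ of all batches are uniform and independent, by Lemma~\ref{lem:triples}. Each value in part 2 is a fixed wire value minus a different one of them. So part 2 is uniform and independent of part 1.

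Parts 1 and 2, as well as all values that are sealed, are functions of the secrets, the public inputs and the pairs $(r,r')$. They do not depend on the contents of the pads. Since no slot is used twice, part 3 is uniform and independent of parts 1 and 2. Hence only part 4 depends on the secrets.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Correctness follows from Lemma~\ref{lem:triples}. A cycle uses $O(s/m+1)$ batches of $O(n)$ instructions each, and $O(s)$ further instructions. Since $m=\Omega(n)$ and $n=\Theta(t)$, there are $O(s+t)$ regions. Each has $O(N)=O(t)$ gates, which gives the claimed size. The compiler runs in polynomial time by Lemmas~\ref{lem:exp} and~\ref{lem:ag} and Gaussian elimination.

The simulator encodes the all-zero state with $f=1$, runs $\widehat C$, and answers all probes from this execution. It makes one change. For each output, it draws the $\Fresh$ register of $\tau$ uniformly among the words whose content is the true value of that output. Its execution then has the true outputs.

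We may assume that the eavesdropper is deterministic. Fix a possible transcript $T$ of her interaction over finitely many cycles. It specifies inputs, outputs, probed gates and their values. If its outputs are not those of $C$ on its inputs, then $T$ has probability zero in both experiments.

Otherwise, consider the execution in which the inputs and probes are fixed in advance to be those of $T$. By induction along $T$, the adaptive interaction produces $T$ exactly when this execution, with the same randomness, shows the values recorded in $T$. This event is determined by the view of one fixed probe pattern.

In the real experiment, its probability is an average over secrets that consist of the true initial state, $f=0$, and some values $\tau$. In the simulation, the secrets consist of the zero state, $f=1$, and values $\tau$ equal to the outputs in $T$. All these assignments give the same outputs. By Lemma~\ref{lem:fixed}, $T$ has the same probability in both experiments.
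\end{proof}

\section{Applications}\label{sec:apps}

\subsection{Constant-Degree Networks, Proof of Theorem~\ref{thm:network}}

The circuit $C'$ can be evaluated while holding $k'=k+O(1)$ field elements. Choose $t=\lceil4k'/K\rceil$, so that $N=Kt=\Theta(k)$ and $n\ge2k'$. Set $\varepsilon=1/K$.

\smallskip
\noindent\textbf{The Program.}
We keep all live values of $C'$ sealed in one \emph{data pad}. To evaluate a gate, we fetch its operands, proceed as in Section~\ref{sec:compiler}, and seal the result in the next unused slot. When the pad is full, and also at the end of each cycle, we create a new pad. We then fetch the live values one at a time and seal them in its first slots. The encoder seals the initial state in the same way.

A move to a new pad takes $O(k')$ instructions and leaves at least $k'$ free slots. A cycle therefore has $O(s+k)$ instructions. Only $O(1)$ registers are live at any time: the four vector registers of the current batch, at most two data pads, and $O(1)$ scalar registers.

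\smallskip
\noindent\textbf{The Network.}
The nodes are $[N]$. Two nodes are adjacent if some row of $H_0$ or $H_1$ meets both of their columns. We also add a balanced binary tree. The degree is at most $2\Delta^2+3$.

Node $p$ holds the $p$th entry of each live register. It also holds $O(1)$ public values, namely $e_p$ and $e'_p$, the ciphertexts of slot $p$ in the live pads, its input and output bits, and the temporary values for the current gate. To refresh a register, one node of each row $j$ draws $\rho_j$ and sends it to the other nodes of that row. Thus an instruction takes one round, once its coefficients are known to all nodes. Opened values and coefficients are obtained by $O(1)$ sums and broadcasts over the tree, in $O(\log N)$ rounds. These involve only public data.

In \emph{every} round, including those spent on the tree, the nodes apply $\Copy$ to every live register. They execute at most one other instruction in that round. At its end, they erase the old entries, the coins, and the entries of registers that are no longer needed. A cycle takes $O((s+k)\log N)$ rounds, with $O(1)$-bit memories and messages.

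\smallskip
\noindent\textbf{Analysis.}
A register created in one round is an operand only in the next round, and of at most two instructions. So the execution is a program in the sense of Section~\ref{sec:static}. Reading node $p$ in a round reveals no more than cell $p$ of the instructions of that round and the public data. An eavesdropper who reads $\varepsilon N=t$ nodes per round therefore sees at most $t$ cells of each instruction. Lemma~\ref{lem:fixed} applies to this program. The simulator and the transcript argument from the proof of Theorem~\ref{thm:main} now give perfect privacy. \qed

\subsection{Random Probing, Proof of Corollary~\ref{cor:random}}

Apply Theorem~\ref{thm:main}, and let $p_0=1/(6B)$. The probability that at least $t$ gates leak in a given region is at most
\[
\binom{Bt}{t}p_0^{\,t}\le(3Bp_0)^t=2^{-t},
\]
where we take $B$ to be an integer. There are $O(s+t)$ regions. For a suitable $t=O(\kappa+\log s)$, the probability that this happens in some region during a given cycle is thus at most $2^{-\kappa}$.

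The simulator samples the leaking gates itself. They are independent of the execution. Conditioned on any choice of them with at most $t$ gates per region in each cycle, the simulation is perfect by Theorem~\ref{thm:main}. A union bound over the cycles completes the proof. \qed

\begin{thebibliography}{99}\small

\bibitem{Ajt11} M. Ajtai. Secure computation with information leaking to an adversary. STOC 2011.

\bibitem{AIS18} P. Ananth, Y. Ishai and A. Sahai. Private circuits: A modular approach. CRYPTO 2018.

\bibitem{ADDFP15} M. Andrychowicz, I. Damg{\aa}rd, S. Dziembowski, S. Faust and A. Polychroniadou. Efficient leakage resilient circuit compilers. CT-RSA 2015.

\bibitem{ADF16} M. Andrychowicz, S. Dziembowski and S. Faust. Circuit compilers with $O(1/\log(n))$ leakage rate. EUROCRYPT 2016.

\bibitem{ABGNV26} A. Anshu, N. P. Breuckmann, L. Golowich, Q. T. Nguyen and U. Vazirani. Classical adversarial fault-tolerance and PCPs. FOCS 2026. arXiv:2608.16860.

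\bibitem{BELO14} J. Baron, K. El Defrawy, J. Lampkins and R. Ostrovsky. How to withstand mobile virus attacks, revisited. PODC 2014.

\bibitem{Bea91} D. Beaver. Efficient multiparty protocols using circuit randomization. CRYPTO 1991.

\bibitem{BCPRT20} S. Bela\"id, J.-S. Coron, E. Prouff, M. Rivain and A. R. Taleb. Random probing security: Verification, composition, expansion and new constructions. CRYPTO 2020.

\bibitem{BRTV21} S. Bela\"id, M. Rivain, A. R. Taleb and D. Vergnaud. Dynamic random probing expansion with quasi linear asymptotic complexity. ASIACRYPT 2021.

\bibitem{BGV26} N. P. Breuckmann, L. Golowich and U. Vazirani. Fault-tolerant quantum computation with adversarial errors. FOCS 2026. arXiv:2608.16857.

\bibitem{CRVW02} M. Capalbo, O. Reingold, S. Vadhan and A. Wigderson. Randomness conductors and constant-degree lossless expanders. STOC 2002.

\bibitem{CC06} H. Chen and R. Cramer. Algebraic geometric secret sharing schemes and secure multi-party computations over small fields. CRYPTO 2006.

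\bibitem{CGH85} B. Chor, O. Goldreich, J. H{\aa}stad, J. Friedman, S. Rudich and R. Smolensky. The bit extraction problem or $t$-resilient functions. FOCS 1985.

\bibitem{CP17} A. Choudhury and A. Patra. An efficient framework for unconditionally secure multiparty computation. \emph{IEEE Trans. Inf. Theory}, 2017.

\bibitem{DDG23} B. David, G. Deligios, A. Goel, Y. Ishai, A. Konring, E. Kushilevitz, C.-D. Liu-Zhang and V. Narayanan. Perfect MPC over layered graphs. CRYPTO 2023.

\bibitem{DDF14} A. Duc, S. Dziembowski and S. Faust. Unifying leakage models: From probing attacks to noisy leakage. EUROCRYPT 2014.

\bibitem{FLS90} U. Feige, D. Lapidot and A. Shamir. Multiple non-interactive zero knowledge proofs based on a single random string. FOCS 1990.

\bibitem{FP23} O. Fischer and M. Parter. Distributed CONGEST algorithms against mobile adversaries. PODC 2023.

\bibitem{GS96} A. Garcia and H. Stichtenoth. On the asymptotic behaviour of some towers of function fields over finite fields. \emph{J. Number Theory}, 1996.

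\bibitem{GJR18} D. Goudarzi, A. Joux and M. Rivain. How to securely compute with noisy leakage in quasilinear complexity. ASIACRYPT 2018.

\bibitem{GPRV21} D. Goudarzi, T. Prest, M. Rivain and D. Vergnaud. Probing security through input-output separation and revisited quasilinear masking. \emph{IACR TCHES}, 2021.

\bibitem{HIKN08} D. Harnik, Y. Ishai, E. Kushilevitz and J. B. Nielsen. OT-combiners via secure computation. TCC 2008.

\bibitem{HLW06} S. Hoory, N. Linial and A. Wigderson. Expander graphs and their applications. \emph{Bull. Amer. Math. Soc.}, 2006.

\bibitem{ISW03} Y. Ishai, A. Sahai and D. Wagner. Private circuits: Securing hardware against probing attacks. CRYPTO 2003.

\bibitem{LRR19} F. G. Lacerda, J. M. Renes and R. Renner. Classical leakage resilience from fault-tolerant quantum computation. \emph{J. Cryptology}, 2019.

\bibitem{OY91} R. Ostrovsky and M. Yung. How to withstand mobile virus attacks. PODC 1991.

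\bibitem{OW84} L. H. Ozarow and A. D. Wyner. Wire-tap channel II. \emph{AT\&T Bell Lab. Tech. J.}, 1984.

\bibitem{SAK01} K. W. Shum, I. Aleshnikov, P. V. Kumar, H. Stichtenoth and V. Deolalikar. A low-complexity algorithm for the construction of algebraic-geometric codes better than the Gilbert--Varshamov bound. \emph{IEEE Trans. Inf. Theory}, 2001.

\bibitem{SS96} M. Sipser and D. A. Spielman. Expander codes. \emph{IEEE Trans. Inf. Theory}, 1996.

\bibitem{TDC07} A. Thangaraj, S. Dihidar, A. R. Calderbank, S. W. McLaughlin and J.-M. Merolla. Applications of LDPC codes to the wiretap channel. \emph{IEEE Trans. Inf. Theory}, 2007.

\end{thebibliography}
\end{document}
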